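\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\aaa}{\mathfrak{a}}
\newcommand{\bbb}{\mathfrak{b}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\rad}{\operatorname{rad}}

\title[Klyachko models beyond the unitary dual]{Symplectic and Klyachko models beyond the unitary dual of the general linear group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For a $p$-adic field $F$ we classify all irreducible representations of $GL_n(F)$ that have a symplectic model. The answer is an explicit condition on the Langlands multisegment. We deduce a necessary and sufficient condition for the existence of a Klyachko model, valid whenever Zelevinsky segments with a common end have lengths of the same parity.
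\end{abstract}

\maketitle

\section{Introduction}

Offen and Sayag proved in \cite{OS1} that every irreducible unitary representation of a $p$-adic general linear group has a Klyachko model. Without unitarity such a model need not exist, and the problem becomes one of classification. Even for the symplectic model, from which the other models are obtained by derivatives, this problem has remained open. We solve it here for the symplectic model. For the mixed models we solve it under a parity hypothesis, which holds in particular for all ladder representations.

We first fix notation. Let $F$ be a $p$-adic field, $\psi$ a non-trivial character of $F$, $G_n=GL_n(F)$, and $U_n\subset G_n$ the upper unitriangular group. For $n=2k+r$ put
\[
H_{2k,r}=\left\{\begin{pmatrix}h&X\\0&u\end{pmatrix}:h\in Sp(2k),\ u\in U_r,\ X\in M_{2k\times r}(F)\right\},
\]
and let $\psi_r$ be its character $\psi(u_{1,2}+\dots+u_{r-1,r})$. All representations of $G_n$ are smooth, complex and of finite length. A representation $\pi$ has a \emph{Klyachko model of type $r$} if $\Hom_{H_{2k,r}}(\pi,\psi_r)\ne0$. For $r=0$ we say that $\pi$ is \emph{distinguished}. In the main statements of \cite{OS1} the two diagonal blocks appear in the other order; the contragredient exchanges the two conventions.

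Fix an irreducible cuspidal representation $\rho$ of $G_d$, and put $\nu=|\det|$ and $\rho_i=\nu^i\rho$. An irreducible representation is a product of irreducible representations supported on distinct lines $\{\rho_i:i\in\mathbb Z\}$. It is distinguished (respectively, has a Klyachko model) if and only if the same is true of each factor \cite{MOS}. So nothing is lost by working on one line.

A segment is an interval of integers $\Delta=[a,b]$. It has beginning $a$, end $e(\Delta)=b$ and length $\ell(\Delta)=b-a+1$. Put $[a]=[a,a]$, $\nu\Delta=[a+1,b+1]$ and $\Delta^\vee=[-b,-a]$. A multisegment $\m$ is a finite formal sum of segments. We write $L(\m)$ and $Z(\m)$ for the irreducible representations attached to $\m$ and $\rho$ by the Langlands and Zelevinsky classifications; thus $L(\Delta)$ is essentially square integrable. Following \cite{MOS}, $\m$ is \emph{of Speh type} if $\m=\n+\nu\n$ for a (necessarily unique) multisegment $\n$.

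\subsection{The symplectic case}
Let $s\in\{1,2\}$. An \emph{$s$-chain} is a sequence of segments $\Delta_1,\dots,\Delta_k$ with
\[
e(\Delta_{j+1})=e(\Delta_j)+s,\qquad \ell(\Delta_{j+1})\le\ell(\Delta_j).
\]
It \emph{starts} at $p=e(\Delta_1)$, \emph{finishes} at $f=e(\Delta_k)$, and has \emph{type} $(p,f)$. Suppose that a multisegment is partitioned into $s$-chains. Let $\Delta^+$ be the successor of $\Delta$ in its chain, with $\ell(\Delta^+)=0$ if there is none. A chain is \emph{older} than another if it starts earlier, and we use the same word for their members. For $j=1,2$ consider the property
\begin{equation}\tag{$G_j$}
\left.\begin{array}{c}\Delta'\text{ older than }\Delta,\\ e(\Delta')=e(\Delta)-j,\quad \ell(\Delta')\ge\ell(\Delta)\end{array}\right\}
\ \Longrightarrow\ \ell(\Delta'^+)\ge\ell(\Delta).
\end{equation}
A partition into $s$-chains is \emph{greedy} if it satisfies $(G_s)$. One is obtained as follows. List the segments by decreasing length, and for equal lengths by increasing end. Append each $\Delta$ in turn to an oldest chain currently finishing at $e(\Delta)-s$. If there is none, let $\Delta$ start a new chain.

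\begin{definition}
A multisegment $\n$ is \emph{right balanced} if, in a greedy partition of $\n$ into $2$-chains,
\[
\sgn\bigl(\ell(\Delta')-\ell(\Delta)\bigr)=\sgn\bigl(\ell(\Delta'^+)-\ell(\Delta)\bigr)
\]
whenever $\Delta'$ is older than $\Delta$ and $e(\Delta')=e(\Delta)-1$. Here $\sgn 0=0$. It is \emph{balanced} if both $\n$ and $\n^\vee$ are right balanced.
\end{definition}

The choice of greedy partition is immaterial (see \S\ref{ss:defect}). Our main result is the following.

\begin{theorem}\label{thm:sp}
The representation $L(\m)$ is distinguished if and only if $\m=\n+\nu\n$ with $\n$ balanced.
\end{theorem}

For instance, if the segments of $\m$ have distinct beginnings and distinct ends, then $L(\m)$ is distinguished exactly when $\m$ is of Speh type. In general balance is a real restriction. The multisegment $[0]+[1]+[2]$ is balanced, but $\n=[0]+[1]+[2,3]$ is not. Thus
\[
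L(\n+\nu\n)=Z([0,3]+[1,2]+[3,4])
\]
is not distinguished, although its Langlands multisegment is of Speh type and its Zelevinsky segments have even length.

\subsection{The mixed case}
To \emph{shorten} $[a,b]$ is to replace it by $[a,b-1]$, discarding it if $a=b$. Call a segment even or odd according to its length. Let $\aaa^\flat$ be obtained from the multisegment $\aaa$ by shortening every odd segment.

\begin{theorem}\label{thm:kl}
Suppose that no even segment of $\aaa$ has the same end as an odd one. Then $Z(\aaa)$ has a Klyachko model if and only if
\begin{enumerate}
\item $\aaa$ does not contain an even segment $[a',b-1]$ and an odd segment $[a,b]$ with $a'<a$, and
\item $Z(\aaa^\flat)=L(\n+\nu\n)$ with $\n$ balanced.
\end{enumerate}
The type of the model is $d$ times the number of odd segments of $\aaa$.
\end{theorem}

Condition (2) is effective, by the algorithm of M{\oe}glin and Waldspurger \cite{MW}. For a Speh representation, (1) is vacuous and $\n$ has the form $\Delta+\nu^2\Delta+\cdots$, which is balanced. The existence of a Klyachko model is preserved by products \cite{MOS}. By Tadi\'c's classification, Theorem \ref{thm:kl} therefore implies the local theorem of \cite{OS1}. We do not obtain a criterion for the mixed models when an even and an odd segment share an end. That case remains open.

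\subsection{Earlier work and the method of proof}
The $p$-adic theory begins with Heumos and Rallis \cite{HR}. Uniqueness and disjointness of the models were proved in \cite{OS2}. Mitra \cite{M} classified the irreducible distinguished representations of $G_4$ and $G_6$. Mitra, Offen and Sayag \cite{MOS} determined the ladder representations with a Klyachko model. They also showed that all segments of $\aaa$ are even if $Z(\aaa)$ is distinguished. Shtotland \cite{Sht} reproved the last fact geometrically for representations with an Iwahori fixed vector. He gave a sheaf-theoretic reformulation of distinction and left the classification open.

That $\m$ is of Speh type when $L(\m)$ is distinguished was reduced in \cite{MOS} to a combinatorial hypothesis, and proved there in special cases, including that of distinct segments. Sharma \cite{Sha} verified the hypothesis for a larger class. We do not prove the hypothesis itself, but Theorem \ref{thm:sp} and Proposition \ref{prop:std} give its consequences for irreducible and standard modules unconditionally.

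The proof of Theorem \ref{thm:sp} uses certain compositions of Jacquet functors that preserve distinction. In \S\ref{s:nec} they give the necessity of balance. In \S\ref{s:reg} we treat multisegments with distinct beginnings and distinct ends, by a parity argument in category $\mathcal O$. In \S\ref{s:suf} a dimension count shows that every balanced multisegment can be reached from these. The varieties used there are modelled on the commuting varieties of \cite{MW}, with an operator of degree two in place of degree one. The passage to mixed models in \S\ref{s:kl} follows the derivative method of \cite{OS1}.

\section{Chains and Jacquet modules}

\subsection{Greedy partitions}
Let $\m(c,l)$ be the multiplicity in $\m$ of the segment with end $c$ and length $l$, and put $N_c(\m)=\sum_l\m(c,l)$. Given a greedy partition into $s$-chains, let $R^s_\m(p,c;l)$ count the segments with end $c$ and length $\ge l$ whose chains start at or before $p$. For $c\le p$ the last condition is automatic. For $c>p$ we have
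\begin{equation}\label{eq:rec}
R^s_\m(p,c;l)=\min\bigl\{R^s_\m(p,c-s;l),\ R^s_\m(p,c;l+1)+\m(c,l)\bigr\}.
\end{equation}
Indeed, both terms are upper bounds, for any partition. If a segment with end $c$ and length $l$ lies in a chain starting after $p$, the first bound is attained by $(G_s)$. Otherwise the second is attained.

Hence these numbers do not depend on the greedy partition. Put $R^s_\m(p,c)=R^s_\m(p,c;1)$. These values determine the multiset of types of the chains. Moreover, for $p\le c$, the number $R^1_\m(p,c)$ is the largest number of disjoint $1$-chains of type $(p,c)$ in $\m$.

A greedy partition into $1$-chains gives two well defined operations. The \emph{free segments at $i$} are the first members of the chains starting at $i$. If there are any, $\partial_i\m$ is obtained by shortening a shortest one. The \emph{sweep} $\sigma_q\m$ is obtained by shortening all members of all chains that start at or after $q$.

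\begin{lemma}\label{lem:rsk}
Suppose that $\m'=\partial_i\m$ and that no segment is discarded. Then $R^1_{\m'}(p,c)=R^1_\m(p,c)$ for $p<i\le c$, and $R^1_{\m'^\vee}(p,c)=R^1_{\m^\vee}(p,c)$ for all $p\le c$.
\end{lemma}
\begin{proof}
Regard $\m$ as a matrix of non-negative integers indexed by beginnings and ends. Reverse the order on the ends and apply the Robinson--Schensted--Knuth correspondence. By Greene's theorem, $R^1_\m(p,c)$ is the number of columns of length $c-p+1$ in the shape attached to the submatrix with ends in $[p,c]$. The operation $\partial_i$ is the usual crystal operator for the letters $i-1,i$ in the alphabet of ends. Such an operator preserves the shape and the tableau recording the beginnings (see \cite{vL}). Applied to the submatrix, this gives the first assertion. The second follows because the tableau of beginnings determines the shape attached to every interval of beginnings.
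\end{proof}

The \emph{double} of a $2$-chain $\Delta_1,\dots,\Delta_k$ is the $1$-chain $\Delta_1,\nu\Delta_1,\dots,\Delta_k,\nu\Delta_k$.

\begin{lemma}\label{lem:double}
The double of a partition of $\n$ into $2$-chains is a greedy partition of $\n+\nu\n$ if and only if the given partition satisfies $(G_1)$ and $(G_2)$.
\end{lemma}
\begin{proof}
Let $\Delta'$ be older than $\Delta$ in $\n$. In the double, $\Delta'$ has a successor of the same length, so it imposes no condition. The pairs $(\nu\Delta',\nu\Delta)$ impose $(G_1)$, and the pairs $(\nu\Delta',\Delta)$ impose $(G_2)$.
\end{proof}

\subsection{The defect}\label{ss:defect}
Fix a greedy partition of $\n$ into $2$-chains. Let $\mathcal P$ be the set of pairs $(\Delta',\Delta)$ with $\Delta'$ older than $\Delta$ and $e(\Delta')=e(\Delta)-1$. Put
\[
\df(\n)=\sum_{(\Delta',\Delta)\in\mathcal P}\Bigl(\sgn\bigl(\ell(\Delta')-\ell(\Delta)\bigr)-\sgn\bigl(\ell(\Delta'^+)-\ell(\Delta)\bigr)\Bigr).
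\]
Every term is non-negative, so $\n$ is right balanced exactly when $\df(\n)=0$. In that case $(G_1)$ holds. Let $h(\n)$ count the pairs in $\mathcal P$ for which $\Delta'$ has no successor, and put
\[
\iota(\n)=\sum_{e(\Gamma')=e(\Gamma)+1}\sgn\bigl(\ell(\Gamma')-\ell(\Gamma)\bigr),
\]
a sum over pairs of segments of $\n$. Each pair of segments with adjacent ends is $\{\Delta',\Delta\}$ or $\{\Delta,\Delta'^+\}$ for a unique $(\Delta',\Delta)\in\mathcal P$. Therefore
\begin{equation}\label{eq:def}
\df(\n)=h(\n)-\iota(\n).
\end{equation}
The number $h(\n)$ also counts the pairs of chains of types $(p',f')$ and $(p,f)$ with
\begin{equation}\label{eq:link}
p'\not\equiv p\pmod 2,\qquad p'<p\le f'+1\le f.
\end{equation}
In particular $h(\n)$ and $\df(\n)$ depend only on $\n$. A chain forms such a pair, in either order, with a given chain of type $(p,f)$ if and only if exactly one of $p-1$ and $f+1$ is among its ends. So for any fixed integer $i$,
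\begin{equation}\label{eq:h}
h(\n)=\sum\bigl(N_{p-1}(\n)+N_{f+1}(\n)-2R^2_\n(p-1,f+1)\bigr),
\end{equation}
where the sum is over the chains whose type $(p,f)$ has $p\equiv i\pmod2$.

\subsection{Jacquet modules}
We write $J$ for normalized Jacquet functors. By a theorem of Gelfand and Kazhdan \cite{GK}, the contragredient of an irreducible representation is its twist by $g\mapsto{}^tg^{-1}$. We use two consequences. First, an irreducible representation embeds in a product of irreducible representations if and only if it is a quotient of the reversed product. Second, $L(\m)$ is distinguished if and only if $L(\m^\vee)$, formed with the contragredient of $\rho$, is distinguished. The next result is from \cite{J,Mi}; see also \cite[\S5]{LM}.

\begin{theorem}[Jantzen, M\'{\i}nguez]\label{thm:JM}
Suppose that $\m$ has $k$ free segments at $i$, and let $\m'$ be obtained by shortening all of them.
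\begin{enumerate}
\item $L(\m)$ is a quotient of $L(\m')\times\rho_i^{\times k}$. If $k>0$, it is also a quotient of $L(\partial_i\m)\times\rho_i$.
\item A Jacquet module of $L(\m)$ has an irreducible subquotient $\rho_i^{\otimes j}\otimes\tau$ if and only if $j\le k$. For $j=k$ one has $\tau=L(\m')$.
\item Assertion (2) also holds for $Z(\m)$, with $\tau\otimes\rho_i^{\otimes j}$ and $\tau=Z(\m')$.
\end{enumerate}
\end{theorem}

We often use that a non-zero equivariant map on a filtered representation induces one on some graded piece. The next lemma is a case of the orbit analysis of \cite{HR,MOS}.

\begin{lemma}\label{lem:mackey}
Let $\delta$ be an irreducible essentially square integrable representation of $G_m$, and $X$ a representation of $G_{n-m}$, with $n$ even. Then
\[
\Hom_{Sp(n)}(X\times\delta,\cc)\simeq\Hom_{G_m\times Sp(n-2m)}\bigl(J_{(m,n-2m)}X,\ \nu\delta\otimes1\bigr),
\]
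where the right side is zero if $n<2m$.
\end{lemma}
\begin{proof}
Filter $X\times\delta$ by the $Sp(n)$-orbits on the subspaces $W\subset F^n$ of dimension $n-m$. An orbit is determined by the rank $2j$ of the form on $W^\perp$. Write $W^\perp=V\oplus(W\cap W^\perp)$. The stabilizer of $W$ contains a subgroup which acts trivially on $W$, acts on $W^\perp$ as $Sp(V)\ltimes\Hom(V,W\cap W^\perp)$, and is generated by unipotent elements. If $j>0$, a contribution from this orbit would make the $G_{2j}$-factor of a Jacquet module of $\delta$ distinguished. That factor is irreducible and generic, so this is impossible \cite{OS2}.

Only the closed orbit $j=0$ remains, and it gives a quotient of $X\times\delta$. Its stabilizer is the parabolic subgroup of $Sp(n)$ with Levi factor $G_m\times Sp(n-2m)$ and modulus $\nu^{n-m+1}$. The normalizations of induction and of $J$ contribute $\nu^{n/2}$ and $\nu^{n/2-m}$, and $G_m$ acts on $\delta$ through inverse transpose. Frobenius reciprocity now gives the formula.
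\end{proof}

\section{Necessity of the condition}\label{s:nec}

\subsection{Operations that preserve distinction}

\begin{lemma}\label{lem:pair}
Suppose that $L(\m)$ is distinguished, and that $\m$ has a free segment at $i$ and none at $i+1$. Then $\partial_i\m$ has exactly one free segment at $i+1$, and $L(\partial_{i+1}\partial_i\m)$ is distinguished.
\end{lemma}
\begin{proof}
By \eqref{eq:rec}, $\partial_i\m$ has at most one free segment at $i+1$. The representation $L(\partial_i\m)\times\rho_i$ is distinguished. By Lemma \ref{lem:mackey}, a Jacquet module of $L(\partial_i\m)$ has an irreducible subquotient $\rho_{i+1}\otimes\tau$ with $\tau$ distinguished. Apply Theorem \ref{thm:JM}(2).
\end{proof}

\begin{lemma}\label{lem:sweep}
If $L(\m)$ is distinguished, then so is $L(\sigma_q\m)$ for every $q$. Moreover, every chain in a greedy partition of $\m$ into $1$-chains has an even number of members.
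\end{lemma}
\begin{proof}
Put $\m_{q-1}=\m$. For $i\ge q$, let $\m_i$ be obtained from $\m_{i-1}$ by shortening all its free segments at $i$, and let $k_i$ be their number. We claim that these are the segments of $\m$ with end $i$ whose chains start at or after $q$. By induction, the segments of $\m_{i-1}$ with end $i-1$ are those of $\m$ with that end whose chains start before $q$. The claim then follows from \eqref{eq:rec} with $p=q-1$. In particular $\m_i=\sigma_q\m$ for large $i$.

Define $g_{q-1}=0$ and $g_i=k_i-g_{i-1}$. We show by induction that $g_i\ge0$ and that $L(\m_i)\times\rho_i^{\times g_i}$ is distinguished. Put
\[
Y(k,g)=L(\m_i)\times\rho_i^{\times k}\times\rho_{i-1}^{\times g}.
\]
By Theorem \ref{thm:JM}(1) and the induction hypothesis, $Y(k_i,g_{i-1})$ is distinguished. Suppose that $Y(k,g)$ is distinguished and $g>0$, and apply Lemma \ref{lem:mackey} to its last factor. No Jacquet module of $L(\m_i)$ has a subquotient $\rho_i\otimes\tau$. So the only pieces of $J\,Y(k,g-1)$ that can contribute are copies of $\rho_i\otimes Y(k-1,g-1)$, by the geometric lemma \cite{BZ}. Thus $k>0$ and $Y(k-1,g-1)$ is distinguished. Repeating this completes the induction.

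For large $i$ we have $k_{i+1}=0$, which forces $g_i=0$. This proves the first assertion, and gives
\[
\sum_{i\ge q}(-1)^ik_i=\sum_{i\ge q}(-1)^i(g_i+g_{i-1})=0.
\]
The left side equals $\sum_{p\ge q}(-1)^po_p$, where $o_p$ counts the chains that start at $p$ and have an odd number of members. Since $q$ is arbitrary, all $o_p$ vanish.
\end{proof}

\begin{proposition}\label{prop:double}
If $L(\m)$ is distinguished, then $\m=\n+\nu\n$, and each of $\n$ and $\n^\vee$ has a partition into $2$-chains satisfying $(G_1)$ and $(G_2)$.
\end{proposition}
\begin{proof}
Fix a greedy partition of $\m$ into $1$-chains. For $q$ very negative, $\sigma_q$ shortens every segment. Applying this $l-1$ times leaves the segments that had length $\ge l$, and their induced partition is greedy. By Lemma \ref{lem:sweep}, each chain of $\m$ has an even number of members of length $\ge l$, for every $l$. So each chain is a double, and Lemma \ref{lem:double} applies. The same argument applies to $\m^\vee=\nu^{-1}(\n^\vee+\nu\n^\vee)$.
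\end{proof}

\subsection{Proof of necessity in Theorem \ref{thm:sp}}
Let $L(\m)$ be distinguished and $\m\ne0$. Write $\m=\n+\nu\n$ and fix partitions as in Proposition \ref{prop:double}. We prove that $\df(\n)+\df(\n^\vee)=0$ by induction on the total length of $\m$.

Let $i$ be the largest start of a chain of $\n$, and $k$ the number of chains starting there. Let $\Delta$ be a shortest among their first members, and put $l=\ell(\Delta)$. Lemma \ref{lem:pair} shows that $L(\m')$ is distinguished, where $\m'=\partial_{i+1}\partial_i\m$. The operation $\partial_i$ shortens $\Delta$. Both $\m$ and $\m'$ are of Speh type, so both have an even number of segments of each length. Hence $\partial_{i+1}$ also shortens a segment of length $l$, which must be $\nu\Delta$. Thus $\m'=\n'+\nu\n'$, where $\n'$ is obtained from $\n$ by shortening $\Delta$. It suffices to prove
\begin{equation}\label{eq:inv}
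\df(\n)+\df(\n^\vee)=\df(\n')+\df(\n'^\vee).
\end{equation}

Put $\n_0=\n-\Delta$. A greedy partition of $\n_0$ is obtained by keeping the chains that start before $i$ and partitioning the other segments greedily. Their ends are $\ge i$ and congruent to $i$ modulo $2$, and $k-1$ of the new chains start at $i$. The only terms of $\df(\n)$ that are lost are those of the pairs $(\Delta',\Delta)$ with $e(\Delta')=i-1$. By $(G_1)$, such a term is $1$ if $\ell(\Delta')>l=\ell(\Delta'^+)$ and is $0$ otherwise; also $\ell(\Delta')=l$ implies $\ell(\Delta'^+)=l$. Since no chain starts at $i+1$, we get
\begin{equation}\label{eq:alpha}
\df(\n)-\df(\n_0)=\alpha:=\n(i+1,l)-\n(i-1,l).
\end{equation}

\emph{Case 1: $l=1$.} Here $\n'=\n_0$. By $(G_2)$, every copy of $[i-2]$ in $\n$ is followed by a copy of $[i]$, so $\n(i,1)>\n(i-2,1)$. With $\p=\n^\vee$ and $j=-i$, this reads $\p(j,1)>\p(j+2,1)$.

Consider the youngest chains of $\p$ that contain a copy of $[j]$. One of them, say $T$, finishes at $j$. Otherwise $(G_2)$ would give every copy of $[j]$ a successor $[j+2]$. Deleting $[j]$ from $T$ leaves a greedy partition of $\p'=\n'^\vee$. Indeed, a new failure of $(G_2)$ would require a copy of $[j]$ in a chain younger than $T$.

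By $(G_1)$, no chain older than $T$ finishes at $j-1$. So $h(\p)-h(\p')$ is the number of segments younger than $T$ with end $j+1$, minus the number with end $j-1$. The chains older than $T$ contain equally many segments with these two ends. Hence
\[
h(\p)-h(\p')=N_{j+1}(\p)-N_{j-1}(\p).
\]
Directly from the definition,
\[
\iota(\p)-\iota(\p')=\bigl(N_{j+1}(\p)-\p(j+1,1)\bigr)-\bigl(N_{j-1}(\p)-\p(j-1,1)\bigr).
\]
By \eqref{eq:def}, $\df(\p)-\df(\p')=\p(j+1,1)-\p(j-1,1)=-\alpha$. Together with \eqref{eq:alpha} this gives \eqref{eq:inv}.

\emph{Case 2: $l\ge2$.} Put $\beta=\n(i,l-1)-\n(i-2,l-1)$. Proposition \ref{prop:double} applies to both $\m$ and $\m'$. So the types of the greedy $2$-chains of $\n$, $\n'$ and their duals can be read from the types of the corresponding $1$-chains. By Lemma \ref{lem:rsk}, $h(\n^\vee)=h(\n'^\vee)$.

Write $\Delta=[a,i]$. Lengthening $[a,i-1]$ to $\Delta$ adds $1$ to $\iota(\n'^\vee)$ for each copy of $[a+1,i]$ or $[a+1,i+1]$. It subtracts $1$ for each copy of $[a-1,i-2]$ or $[a-1,i-1]$. Therefore
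\begin{equation}\label{eq:dual}
\df(\n^\vee)-\df(\n'^\vee)=-\alpha-\beta.
\end{equation}

Next we compare $\n'=\n_0+[a,i-1]$ with $\n_0$. Let $x$ be the number of chains of $\n$ finishing at $i-2$. Then $N_i(\n_0)-N_{i-2}(\n_0)=k-1-x$. If only segments of length $\ge l$ are counted, the difference is $k-1$, by $(G_2)$ and the choice of $\Delta$. It follows that
\begin{equation}\label{eq:iota}
\iota(\n')-\iota(\n_0)=2(k-1)+\beta-(k-1-x)=k-1+x+\beta.
\end{equation}

We compute $h(\n')-h(\n_0)$ from \eqref{eq:h}. The chains with $p\equiv i\pmod 2$ may be taken to be the same for $\n'$ and $\n_0$. We claim that, for each of them, $R^2(p-1,f+1)$ is the same for $\n'$ as for $\n_0$, or equivalently as for $\n$.

For $f<i-2$ this is clear. For $f\ge i$ and $p\le i$ it follows from Lemma \ref{lem:rsk}: the $1$-chains that start at or before $i-1$ and finish at or after $i+1$ have the same types in $\m$ and $\m'$. The same fact gives
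\[
R^2_{\n'}(i-1,f+1)=R^2_\n(i-1,f+1)=N_{f+1}(\n)\qquad(f\ge i,\ f\equiv i\bmod 2),
\]
which settles the case $p>i$.

Finally let $f=i-2$, and let $l'$ be the length of the last member of the chain. By $(G_2)$ we have $l'<l$. By $(G_1)$,
\[
R^2_\n(p-1,i-1;l')=R^2_\n(p-1,i-3;l').
\]
By \eqref{eq:rec}, adding a segment with end $i-1$ cannot change the left side. The added segment has length $l-1\ge l'$, so the recursion also gives the same values at all lengths below $l'$. This proves the claim.

In \eqref{eq:h}, the term $N_{p-1}$ increases by one for the $k-1$ chains starting at $i$. The term $N_{f+1}$ increases by one for the $x$ chains finishing at $i-2$. Thus $h(\n')-h(\n_0)=k-1+x$, and \eqref{eq:iota} yields $\df(\n')-\df(\n_0)=-\beta$. With \eqref{eq:alpha} and \eqref{eq:dual} this gives \eqref{eq:inv}. \qed

\section{Multisegments with distinct beginnings and ends}\label{s:reg}

\subsection{Standard modules}
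Order the segments $\Delta_j=[a_j,b_j]$ of $\m$ so that $a_1\ge\dots\ge a_t$. The standard module $\lambda(\m)=L(\Delta_1)\times\dots\times L(\Delta_t)$ does not depend on the choice of such an order, and $L(\m)$ is its unique irreducible quotient.

\begin{proposition}\label{prop:std}
If $\lambda(\m)$ is distinguished, then $\m$ is of Speh type. Conversely, if $\m$ is of Speh type and has distinct beginnings, then $\lambda(\m)$ is distinguished.
\end{proposition}

The removal of an extreme segment in the proof is as in \cite{MOS,Sha}. The additional point is that the remaining factors may be reordered after each step.

\begin{proof}
We use induction on $t$. Take $\Delta_t=[a,b]$ with $b$ maximal among the segments with the smallest beginning. Let $X$ be the product of the first $t-1$ factors, and apply Lemma \ref{lem:mackey}. The Jacquet module of $X$ is glued from the representations
\[
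\prod_{j<t}L([c_j,b_j])\ \otimes\ \prod_{j<t}L([a_j,c_j-1]),\qquad a_j\le c_j\le b_j+1.
\]
If $\lambda(\m)$ is distinguished, then for one of them the first factor has the quotient $L(\nu\Delta_t)$ and the second is distinguished.

Let $j_1<\dots<j_k$ be the indices with $c_j\le b_j$. By Frobenius reciprocity, the corresponding segments $[c_j,b_j]$ partition $[a+1,b+1]$ in increasing order. From $c_{j_1}=a+1$ we get $a_{j_1}\le a+1$. From $b_{j_k}=b+1$ and the choice of $b$ we get $a_{j_k}\ge a+1$. So all $\Delta_{j_v}$ begin at $a+1$, and $\Delta_{j_k}=\nu\Delta_t$. Their remainders $[a_{j_v},c_{j_v}-1]$ are $\emptyset,\Delta_{j_1},\dots,\Delta_{j_{k-1}}$. The second factor is therefore $\lambda(\m-\Delta_t-\nu\Delta_t)$, and the first assertion follows.

In the converse, $\Delta_{t-1}=\nu\Delta_t$ is the only segment of $X$ containing $a+1$. Hence $L(\nu\Delta_t)\otimes\lambda(\m-\Delta_t-\nu\Delta_t)$ is the only piece whose first factor has the cuspidal support of $L(\nu\Delta_t)$. It is thus a direct summand, and Lemma \ref{lem:mackey} completes the induction.
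\end{proof}

\subsection{Category $\mathcal O$}
For integers $a,b$ and $w\in S_N$ put
\[
\m_w=\sum_{j=1}^N[a-w(j),b-j].
\]
Let $M_w$ and $L_w$, for $w\in S_N$, be the Verma modules and simple modules in the principal block $\mathcal O_0$ of $\mathfrak{gl}_N(\cc)$, with $M_1$ dominant. We need two known facts.

\begin{theorem}[Arakawa--Suzuki, Fujita]\label{thm:AS}
If $b-a$ is large, there is an exact, fully faithful functor $\Phi$ from $\mathcal O_0$ to representations of a group $G_n$ such that $\Phi(M_w)=\lambda(\m_w)$ and $\Phi(L_w)=L(\m_w)$.
\end{theorem}

The functor to modules over the degenerate affine Hecke algebra, and its values on Verma and simple modules, are given in \cite{AS,Su}. It is fully faithful by \cite[Theorem 5.18]{F}. One passes to representations on the line of $\rho$ by the equivalences of \cite{Lu,BK}. By induction on length, every subrepresentation of $\Phi(M)$ comes from a submodule of $M$.

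The second fact is a consequence of the Kazhdan--Lusztig theorem in Vogan's form \cite[\S\S8.10--8.11]{Hu}:
\begin{equation}\label{eq:parity}
\Ext^1_{\mathcal O}(M_x,L_w)=0\quad\text{if }\sgn x=\sgn w.
\end{equation}

\begin{proposition}\label{prop:reg}
If $\m$ is of Speh type and has distinct beginnings and distinct ends, then $L(\m)$ is distinguished.
\end{proposition}
\begin{proof}
First let $\m=\m_w$ with $b-a$ large. If $\m_x$ is of Speh type, then $x$ permutes the pairs $\{2j-1,2j\}$ and preserves the order within each. So $x$ is even. In particular $w$ is even.

By Proposition \ref{prop:std}, $\Phi(M_w)$ has a non-zero invariant form $\varphi$. The largest subrepresentation in $\ker\varphi$ is $\Phi(M')$ for some $M'\subset\rad M_w$. We must show that $V=(\rad M_w)/M'$ is zero.

If it is not, a maximal weight of $V$ gives $x\ne w$ and non-zero maps $M_x\to V$ and $V\to M_x^\vee$, where $M_x^\vee$ is the dual Verma module. The form $\varphi$ is non-zero on every non-zero subrepresentation of $\Phi(V)$. So the first map shows that $\lambda(\m_x)$ is distinguished, and $x$ is even by Proposition \ref{prop:std}. The second map shows that $\Hom(\rad M_w,M_x^\vee)\ne0$. As $\Hom(M_w,M_x^\vee)=0$, we obtain
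\[
\Ext^1_{\mathcal O}(M_x,L_w)\simeq\Ext^1_{\mathcal O}(L_w,M_x^\vee)\ne0.
\]
This contradicts \eqref{eq:parity}.

For general $\m$, take $a$ very negative and $b$ very positive. Choose $w$ so that $\m_w$ matches beginnings to ends in the same relative order as $\m$. Then $\m_w$ is of Speh type. Lower its lowest pair of ends, one step at a time, to their values in $\m$. Then do the same with the next pair, and so on. At each step we have segments $\Delta,\nu\Delta$ with ends $i,i+1$, and no other segment ends at $i-1$, $i$ or $i+1$. So the step is $\partial_{i+1}\partial_i$, and it preserves distinction by Lemma \ref{lem:pair}. The beginnings are adjusted in the same way after passing to the contragredient.
\end{proof}

\section{Sufficiency of the condition}\label{s:suf}

\subsection{Pairs of filtrations}
In this section a \emph{module} is a finite dimensional graded complex vector space with an operator $u$ of degree $2$. We write $\hom_j(A,A')$ for the dimension of the space of maps $A\to A'$ of degree $j$ that commute with $u$. The \emph{string} of type $(p,f)$ is the cyclic module with one basis vector in each of the degrees $p,p+2,\dots,f$. Every module is a sum of strings, whose types are determined by the ranks of the powers of $u$ in each degree. For strings $A,A'$ of types $(p,f),(p',f')$, the number $\hom_{-1}(A,A')$ is $1$ if \eqref{eq:link} holds and $0$ otherwise.

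Let $\n$ consist of $t$ segments $\Delta_j=[a_j,b_j]$. Two decreasing filtrations $B,E$ of $\cc^t$ are in \emph{position} $\n$ if, for some basis $v_1,\dots,v_t$,
\[
B_a=\langle v_j:a_j\ge a\rangle,\qquad E_b=\langle v_j:b_j\ge b\rangle.
\]
Let $X_\n$ be the variety of triples $(B,E,u)$ with $B,E$ in position $\n$ and $u$ an endomorphism such that $uB_a\subset B_{a+2}$ and $uE_b\subset E_{b+2}$ for all $a,b$. It is a vector bundle over a $GL_t(\cc)$-orbit, so it is irreducible. Each point defines modules $Q=\operatorname{gr}E$ and $K=\operatorname{gr}B$.

Let $Q^{<l}\subset Q$ be spanned by the $v_j$ with $\ell(\Delta_j)<l$. In degree $c$ it is the image of $B_{c-l+2}\cap E_c$, so it is a submodule independent of the basis. Let $Q\langle p\rangle$ be the submodule generated by the degrees $\le p$.

\begin{lemma}\label{lem:gen}
At every point of $X_\n$,
\[
\hom_{-1}(Q,Q)\ge h(\n),\qquad\hom_{-1}(K,K)\ge h(\n^\vee).
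\]
There is a dense open subset $X_\n^\circ$ on which both are equalities and the following hold.
\begin{enumerate}
\item The image of $Q\langle p\rangle$ in $Q/Q^{<l}$ has dimension $R^2_\n(p,c;l)$ in degree $c$.
\item $Q$ is a sum of strings whose types are those of the greedy $2$-chains of $\n$.
\end{enumerate}
\end{lemma}
\begin{proof}
The dimensions in (1) have the stated values for $c\le p$. For $c>p$ they satisfy \eqref{eq:rec} with $\le$ in place of equality. So they are at most $R^2_\n(p,c;l)$. These bounds are all attained when $u$ sends each basis vector to that of its successor in a greedy partition, or to zero if there is none. Hence (1) holds generically, and the case $l=1$ gives (2). By \eqref{eq:link}, the generic value of $\hom_{-1}(Q,Q)$ is $h(\n)$. The inequality follows from upper semicontinuity. Passing to the dual vector space identifies $X_\n$ with $X_{\n^\vee}$ and gives the statements about $K$.
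\end{proof}

For a module $A$ put $P(A)=\sum_c\dim A_c\,(\dim A_c+\dim A_{c+1})$.

\begin{lemma}\label{lem:dim}
$2\dim X_\n=2t^2+\iota(\n)+\iota(\n^\vee)-P(Q)-P(K)$.
\end{lemma}
\begin{proof}
For an ordered pair $(j,j')$ put $\mu=\min(a_{j'}-a_j,b_{j'}-b_j)$. The stabilizer of $(B,E)$ has dimension $\#\{\mu\ge0\}$, and the space of operators $u$ has dimension $\#\{\mu\ge2\}$. Thus
\[
\dim X_\n=t^2-\#\{\mu=0\}-\#\{\mu=1\}.
\]
Counting pairs with a common end or a common beginning gives
\[
2\,\#\{\mu=0\}=\sum_c(\dim Q_c)^2+\sum_c(\dim K_c)^2.
\]
A pair with $b_{j'}=b_j+1$ contributes $2$, $1$ or $0$ to $\sum_c\dim Q_c\dim Q_{c+1}-\iota(\n)$, according as $a_{j'}-a_j$ is $>1$, $=1$ or $<1$. Adding the analogous expression for $K$ and $\n^\vee$ gives $2\,\#\{\mu=1\}$.
\end{proof}

\subsection{Inverting a sweep}

\begin{proposition}\label{prop:lift}
Let $\n$ be balanced, let $p_1\le\dots\le p_k$ be the starts of its greedy $2$-chains, and let $1\le j<k$. There is a balanced multisegment $\n'$ with the same number of segments, whose greedy $2$-chains start at
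\[
p_1,\dots,p_j,\ p_{j+1}+1,\dots,p_k+1,
\]
and such that $\sigma_{p_j+1}(\n'+\nu\n')=\n+\nu\n$.
\end{proposition}
\begin{proof}
Put $q=p_j$. Let $A$ be the sum of the strings attached to the first $j$ chains, and $S$ the sum of the others. Then $A$ is generated in degrees $\le q$, and $S$ vanishes in degrees $<q$. In particular $\hom_v(A,S)=0$ for $v<0$. Put $h_v=\hom_v(S,A)$. For $v=0,-1$ we have
\begin{equation}\label{eq:euler}
h_v=\sum_c\dim S_c\,(\dim A_{c+v}-\dim A_{c+v+2}).
\end{equation}
Indeed, the maps from a string of type $(p,f)$ in $S$ form the kernel of the power of $u$ from $A_{p+v}$ to $A_{f+v+2}$. This power is surjective because $p+v+2>q$.

Let $Y$ be the constructible set of pairs $((B,E,u),S')$, where $(B,E,u)\in X_\n^\circ$ and $S'\subset Q$ is a submodule with $S'\simeq S$ and $Q/S'\simeq A$. Since $Q\simeq S\oplus A$, the graph of any degree zero homomorphism $S\to A$ is a possible $S'$. So $\dim Y\ge\dim X_\n+h_0$.

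Given a point of $Y$, define a filtration $E'$ by
\[
E_c\subset E'_c\subset E_{c-1},\qquad E'_c/E_c=S'_{c-1}.
\]
Then $uE'_c\subset E'_{c+2}$. With $S[1]_c=S_{c-1}$, the module $Q'=\operatorname{gr}E'$ fits into an exact sequence
\begin{equation}\label{eq:ses}
0\to A\to Q'\to S[1]\to0.
\end{equation}
The submodule $A$ is $\bigoplus_cE_c/E'_{c+1}$, and it equals $Q'\langle q\rangle$. Hence $E$ and $S'$ can be recovered from $(E',u)$, and the map sending a point of $Y$ to $(B,E',u)$ is injective.

Since $B_c\subset E_c\subset E'_c$, the position of $(B,E')$ is again a multisegment with $t$ segments. Only finitely many positions occur. So for one of them, say $\n'$, the image of $Y$ meets $X_{\n'}$ in a constructible set $Y'$ with
\begin{equation}\label{eq:dimY}
\dim X_{\n'}\ge\dim Y'\ge\dim X_\n+h_0.
\end{equation}

We now estimate the defect of $\n'$. At a point of $Y'$ the module $K$ is unchanged, so $h(\n'^\vee)\le h(\n^\vee)$ by Lemma \ref{lem:gen}. That lemma and \eqref{eq:ses} also give
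\begin{align*}
h(\n')&\le\hom_{-1}(A\oplus S[1],A\oplus S[1])\\
&=\hom_{-1}(A,A)+\hom_{-1}(S,S)+h_0=h(\n)+h_0-h_{-1}.
\end{align*}
On the other hand, by \eqref{eq:euler},
\begin{align*}
P(Q')-P(Q)&=\sum_c\dim S_c\,(\dim A_{c+2}+\dim A_{c+1}-\dim A_c-\dim A_{c-1})\\
&=-h_0-h_{-1}.
\end{align*}
Put $\epsilon=\dim X_{\n'}-\dim X_\n-h_0$, which is non-negative by \eqref{eq:dimY}. Lemma \ref{lem:dim} gives
\[
\iota(\n')+\iota(\n'^\vee)=\iota(\n)+\iota(\n^\vee)+h_0-h_{-1}+2\epsilon.
\]
By \eqref{eq:def} we conclude that
\[
0\le\df(\n')+\df(\n'^\vee)\le\df(\n)+\df(\n^\vee)-2\epsilon=-2\epsilon.
\]
Thus $\n'$ is balanced and $\epsilon=0$. In particular $Y'$ is dense in $X_{\n'}$, so it meets $X_{\n'}^\circ$.

Take a point of $Y'\cap X_{\n'}^\circ$. In degrees $\le q$ the module $Q'$ equals $A$, and in degrees $>q$ we have $A_c=uA_{c-2}$. So the degrees of a minimal set of generators of $Q'$ are those for $A$ together with those for $S[1]$. By Lemma \ref{lem:gen}(2), the chains of $\n'$ start as asserted.

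Since $E_c/E'_{c+1}=Q'\langle q\rangle_c$, Lemma \ref{lem:gen}(1) determines $\dim(B_a\cap E_c)$. It is the number of segments of $\n'$ with beginning $\ge a$ which either end after $c$, or end at $c$ and lie in a chain starting at or before $q$. Hence $\n$ is obtained from $\n'$ by shortening the members of the chains that start after $q$. As $\n'$ is balanced, its greedy partition satisfies $(G_1)$, and the double of that partition is greedy by Lemma \ref{lem:double}. Therefore $\sigma_{q+1}(\n'+\nu\n')=\n+\nu\n$.
\end{proof}

\subsection{Proof of sufficiency in Theorem \ref{thm:sp}}
Let $\n$ be balanced, with $t$ segments. Proposition \ref{prop:lift} increases any chosen gap $p_{j+1}-p_j$ by one and leaves the other gaps unchanged. Apply it until all gaps are at least $2t$. The ends of any two segments then differ by at least $2$. Next do the same for the dual multisegment. This separates the beginnings and does not change the ends.

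We arrive at a multisegment $\n^\sharp$ such that $\m^\sharp=\n^\sharp+\nu\n^\sharp$ has distinct beginnings and distinct ends. Moreover, $\n+\nu\n$ is obtained from $\m^\sharp$ by sweeps and passages to the dual. By Proposition \ref{prop:reg}, $L(\m^\sharp)$ is distinguished. By Lemma \ref{lem:sweep}, so is $L(\n+\nu\n)$. This completes the proof of Theorem \ref{thm:sp}. \qed

\section{Mixed models}\label{s:kl}

\subsection{Derivatives and Zelevinsky modules}
Let $\pi^{(r)}$ be the $r$th Bernstein--Zelevinsky derivative of $\pi$ \cite{BZ}. It is the space of Whittaker coinvariants of $J_{(n-r,r)}\pi$ with respect to $G_r$, and it is exact in $\pi$. As in \cite[\S3]{OS1},
\begin{equation}\label{eq:der}
\Hom_{H_{2k,r}}(\pi,\psi_r)\simeq\Hom_{Sp(2k)}(\pi^{(r)},\cc).
\end{equation}
Order the segments $\Delta_1,\dots,\Delta_t$ of $\aaa$ by weakly increasing beginnings. Put $\zeta(\aaa)=Z(\Delta_1)\times\dots\times Z(\Delta_t)$, and let $\zeta'(\aaa)$ be the reversed product. By \cite{Z}, $Z(\aaa)$ is the unique irreducible quotient of $\zeta(\aaa)$ and the unique irreducible subrepresentation of $\zeta'(\aaa)$, and it occurs in each with multiplicity one. So every non-zero map $\zeta(\aaa)\to\zeta'(\aaa)$ has image $Z(\aaa)$.

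We need the evenness condition of \cite{MOS} in the following form.

\begin{lemma}\label{lem:even}
If $\zeta(\aaa)$ is distinguished, then all segments of $\aaa$ are even.
\end{lemma}
\begin{proof}
Write $\Delta_t=[a,b]$ and $\zeta(\aaa)=X\times Z([a,b])$. This is a quotient of $X\times Z([a+1,b])\times\rho_a$, to which we apply Lemma \ref{lem:mackey}. The segments of $X$ begin at or before $a$, so no Jacquet module of $X$ has a subquotient $\rho_{a+1}\otimes\tau$. Hence $b>a$, and $X\times Z([a+2,b])$ is distinguished. Conclude by induction on the total length.
\end{proof}

\subsection{Proof of Theorem \ref{thm:kl}}
Let $\pi=Z(\aaa)$. By the Leibniz rule, $\zeta(\aaa)^{(r)}$ is glued from the modules $\zeta(\bbb)$, where $\bbb$ is obtained by shortening $r/d$ of the segments of $\aaa$. It vanishes if $d\nmid r$. The same holds for $\zeta'$.

Decompose $\pi^{(r)}$ as a direct sum according to cuspidal support. If a summand is distinguished, then so is some $\zeta(\bbb)$ with that support. Lemma \ref{lem:even} forces $\bbb=\aaa^\flat$, which determines $r$. By \eqref{eq:der}, $\pi$ has a Klyachko model if and only if the summand $\tau$ with the support of $\aaa^\flat$ is distinguished.

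By the hypothesis on $\aaa$, shortening the odd segments is the only way to obtain this support. Hence $\tau$ is the image of a map $\zeta(\aaa^\flat)\to\zeta'(\aaa^\flat)$, and it is either $0$ or $Z(\aaa^\flat)$. In view of Theorem \ref{thm:sp}, it remains to show that $\tau\ne0$ if and only if condition (1) holds.

Let $c_1\le\dots\le c_m$ be the ends of the odd segments, and put $\omega=\rho_{c_m}\otimes\dots\otimes\rho_{c_1}$. An irreducible representation has $\omega$ in its Jacquet module if and only if it embeds in $\rho_{c_m}\times\dots\times\rho_{c_1}$. By \cite{Z}, the only such representation is the generic one with this support. So $\tau\ne0$ if and only if a Jacquet module of $\pi$ has a non-zero subquotient $\tau'\otimes\omega$.

We test this with Theorem \ref{thm:JM}(3), treating the distinct values $c$ of the $c_j$ in increasing order. When $c$ is reached, the odd segments with smaller ends have been shortened. The segments now ending at $c-1$ are the even segments of $\aaa$ with that end. Those ending at $c$ are all odd, and their number is the multiplicity of $\rho_c$ in $\omega$. The step therefore succeeds exactly when all of them are free. This means that there is no even segment $[a',c-1]$ and odd segment $[a,c]$ with $a'<a$, which is condition (1). \qed

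\end{document}
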